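\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\mb}{\overline{M}}
\newcommand{\db}{\overline{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\begin{document}
\title{Positivity in big equivariant quantum $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, up to an explicit sign, the Schubert structure constants of
the big $T$-equivariant quantum $K$-theory of $G/P$ are positive in the sense
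of Graham. We also describe the monomials which occur in them, and bound the
degrees of the curves which contribute.
\end{abstract}
\maketitle

\section{Introduction}

The Schubert structure constants in the cohomology of a flag variety $X=G/P$
count points, so they are nonnegative. Graham (\cite{Gr1}) showed that their
$T$-equivariant versions are polynomials in the simple roots with nonnegative
coefficients, and Mihalcea (\cite{Mi}) proved the same for the small
equivariant quantum cohomology.

Mihalcea's theorem has since been extended in two directions. Anderson and
Chen (\cite{AC}) allowed any number of marked points, which amounts to passing
to the big quantum cohomology. Very recently, Buch, Chaput, Mihalcea and
Perrin (\cite{BCMP}) treated the small equivariant quantum $K$-theory,
building on \cite{Br,AGM}; for $G/B$ see also \cite{QK}. In this paper we
prove the common generalization of these results, for the {\it big}
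equivariant quantum $K$-theory, and we describe which coefficients are
strictly positive.

Fix a maximal torus and a Borel subgroup $T\subset B\subset P$. Let
$\alpha_i$, $s_i$ and $\omega_i$ ($1\le i\le r$) be the simple roots, simple
reflections and fundamental weights, and write
$\omega_i=\sum_k c_{ik}\alpha_k$. The $c_{ik}$ are nonnegative rational
numbers. The ring $K_T(X)$ has a basis of Schubert classes $\cO^u$, of
codimension $\ell(u)$, indexed by the set $W^P$ of minimal coset
representatives. The big quantum product $\star$ of Givental and Lee
(\cite{Gi,Le}) depends on variables $q=(q_i)$ and $t=(t_u)_{u\in W^P}$ (see
\S 5). Its structure constants are defined, for $n\ge 2$, by
\[
\frac{\partial}{\partial t_{u_3}}\cdots\frac{\partial}{\partial t_{u_n}}
\bigl(\cO^{u_1}\star\cO^{u_2}\bigr)\Big|_{t=0}
=\sum_{d}\sum_{w} N_{u_1,\dots,u_n}^{w,d}\,q^d\,\cO^w .
\]
They are virtual characters of $T$, and those with $n=2$ define the small
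ring. Put $y_i=e^{-\alpha_i}-1$. We identify $J\in\z^r$ with
$\sum J_i\alpha_i$, and compare such vectors coordinate by coordinate. Our
main result is the following.\\

\noindent{\bf Theorem.} {\it Let $N=N_{u_1,\dots,u_n}^{w,d}$ and
$m=\ell(w)+\deg q^d+n-2-\sum_j\ell(u_j)$.
\begin{enumerate}
\item[(a)] $(-1)^mN=\sum_J a_Jy^J$ is a polynomial in $y_1,\dots,y_r$ with
nonnegative integer coefficients.
\item[(b)] Suppose $N\neq0$, and let $F_0$ be the homogeneous part of lowest
degree of this polynomial. Then $F_0$ is a covolume polynomial. Moreover
$a_J>0$ if and only if $K\le J\le\mu$ for some monomial $y^K$ of $F_0$ and
some character $e^{-\mu}$ occurring in $N$.
\item[(c)] Let $n_k$ be the number of indices $j$ with $u_js_k<u_j$. Then
$N=0$ unless $d_i\le\sum_k c_{ik}n_k$ for all $i$. In particular, each Taylor
coefficient in $t$ of $\cO^{u_1}\star\cO^{u_2}$ is a polynomial in $q$.
\end{enumerate}}

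\smallskip
Covolume polynomials are recalled in \S 3.1. Part (b) implies that the
exponents of $F_0$ are all the lattice points of a generalized permutohedron,
that its coefficients are log-concave in the directions $\alpha_i-\alpha_j$,
and that the set $\{J:a_J>0\}$ has no gaps. When $m\le0$, the part of degree
$-m$ of $(-1)^mN$ is the cohomological equivariant Gromov--Witten invariant.
So (a) contains the theorems of \cite{Mi} and \cite{AC}, its case $n=2$ is the
theorem of \cite{BCMP}, and (b) sharpens all three. For $n=2$, polynomiality
in $q$ is known from \cite{Kat,ACT}. The inequalities behind (c) are modelled
on those of Leung and Li for the small quantum cohomology of $G/B$
(\cite{LL}).

In \S 7 we show that (a) persists with ancestor insertions but fails with
descendants, and that the convexity of $F_0$ does not extend to the whole
polynomial. The bound in (c) is attained by the square of the point class of
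the Grassmannian $Gr(k,2k)$. We do not claim that it is always optimal, and we
give no criterion for $N\ne0$.

The idea of the proof is to write $a_J$ as the dimension of a space of
logarithmic differential forms. For (a) we follow the strategy of
\cite{Br,AGM,BCMP}, which combines unipotent translates, mixing spaces and
Kawamata--Viehweg vanishing. The divisor used in \cite{BCMP} is no longer big
when there are extra marked points, and we correct it using Kapranov's
morphism. For (b) and (c) we consider all unipotent translates of the Schubert
varieties at once. This gives one irreducible variety $Z$ whose logarithmic
forms control every coefficient. A single form on $Z$ makes a whole range of
coefficients positive, and in large degree $Z$ has no such forms. The covolume
property comes from a theorem of Cid-Ruiz, Li and Matherne (\cite{CLM}). A
question similar to the second half of (b), for Hilbert polynomials of
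multiprojective varieties with rational singularities, is studied in
\cite{CR}.

\section{Schubert varieties in $G/P$}

We work over $\cx$. The center of the connected semisimple group $G$ acts
trivially on $X$, so we assume that $G$ is adjoint. The simple roots are then
a basis of the character group of $T$. Let $U$ be the unipotent radical of
$B$, whose weights are the positive roots. Let $B^-$ be the opposite Borel
subgroup, and $\Delta_P$ the set of simple roots of the Levi subgroup of $P$.
A curve class is written $d=\sum_{\alpha_i\notin\Delta_P}d_i\alpha_i^\vee$,
and $\deg q^d=\int_d c_1(TX)$.

For $w\in W^P$ let $X_w=\overline{BwP/P}$ and $X^w=\overline{B^-wP/P}$, so
that $\dim X_w=\operatorname{codim}X^w=\ell(w)$. Let $\partial X_w$ be the
complement of the open cell in $X_w$. A Bott--Samelson resolution
$\tau:\tX_w\to X_w$ is $B$-equivariant and is an isomorphism over the open
cell. The reduced preimage $\partial\tX_w$ of $\partial X_w$ is a simple
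normal crossing (snc) divisor, and
\begin{equation}\label{BS}
R\tau_*\cO_{\tX_w}=\cO_{X_w},\qquad
R\tau_*\cO_{\tX_w}(-\partial\tX_w)=\cO_{X_w}(-\partial X_w)
\end{equation}
(see \cite{BCMP}, Lemma 5.1). In the same way we have $B^-$-equivariant
resolutions $\tau:\tX^u\to X^u$.

Let $H$ be the anticanonical bundle of $X$. It is very ample and
$G$-linearized. The extremal weight coordinate at $wP$ is a $T$-eigensection
of $H$ whose zero set on $X_w$ is exactly $\partial X_w$.

\begin{lemma}\label{trivial}
Let $M$ be a smooth irreducible $G$-variety and $e:M\to X$ an equivariant map.
Then $e$ is a Zariski locally trivial fibration with smooth irreducible fibre,
and the local trivializations can be chosen to trivialize all $G$-stable
subvarieties of $M$.
\end{lemma}

\begin{proof}
We have $M=G\times^Pe^{-1}(P)$, and $G\to G/P$ has Zariski local sections.
\end{proof}

\section{Equivariant $K$-theory}

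\subsection{General facts}
Let $R(T)=\z[e^{\pm\alpha_1},\dots,e^{\pm\alpha_r}]$ be the representation
ring of $T$, and let $F\mapsto F^\vee$ be the involution
$e^\lambda\mapsto e^{-\lambda}$. If $V$ is a $T$-module, restriction to the
origin identifies $K_T(V)$ with $R(T)$. We will use three tools.

\smallskip
{\it 1. Coefficient formula.} For $J\in\nn^r$ let $\pp_J=\prod_i\pp^{J_i}$,
with hyperplane classes $h_i$ and line bundles $\cO(\lambda)$,
$\lambda\in\z^r$. Put $\one=(1,\dots,1)$, so that
$\omega_{\pp_J}=\cO(-J-\one)$. Consider the principal $T$-bundle on $\pp_J$
for which the character $\lambda$ gives the line bundle $\cO(\lambda)$. For a
$T$-variety $Y$, let $Y_J\to\pp_J$ be the associated bundle with fibre $Y$.
Equivariant sheaves and invariant divisors on $Y$ induce sheaves and divisors
on $Y_J$, which we denote by the same letters.

Any $F\in R(T)$ has a Taylor expansion $\sum a_Jy^J$. The image of $y_i$ in
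$K(\pp_J)$ is minus the class of a hyperplane, and
$\chi(\pp^k,\cO(-1))=\delta_{k,0}$. Hence, as in \cite{AGM},
\begin{equation}\label{coef}
a_J=(-1)^{|J|}\chi\bigl(\pp_J,F\cdot\cO(-\one)\bigr).
\end{equation}

{\it 2. Vanishing theorem.} Let $g:Z\to Y$ be a projective surjective morphism
of irreducible varieties, with $Z$ smooth. Let $E$ be a reduced snc divisor on
$Z$, let $A$ be an effective divisor with support $E$, and let $L$ be a line
bundle. If $L+\varepsilon A$ is $g$-nef and $g$-big for all small rational
$\varepsilon>0$, then
\begin{equation}\label{KV}
R^ig_*\bigl(\omega_Z(E)\otimes L\bigr)=0\quad\text{for }i>0.
\end{equation}
Since $\lceil\varepsilon A\rceil=E$, this is the relative Kawamata--Viehweg
theorem (\cite{KMM}, Theorem 1-2-3).

\smallskip
{\it 3. Multidegrees.} A {\it covolume polynomial} (\cite{Al}) is a limit of
positive multiples of classes of irreducible subvarieties of products of
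projective spaces, written as polynomials in the hyperplane classes. Its set
of exponents is M-convex, i.e. it is the set of lattice points of an integral
generalized permutohedron. Its coefficients satisfy
$a_K^2\ge a_{K+\alpha_i-\alpha_j}\,a_{K-\alpha_i+\alpha_j}$ (see \cite{CLM}).

Let $V$ be a $T$-module whose weights $\beta$ are positive roots, and let
$Y\subset V$ be an irreducible closed $T$-stable subvariety. Its equivariant
class, or multidegree, $[Y]_T\in\z[\alpha_1,\dots,\alpha_r]$ is nonzero, and it
is a covolume polynomial (\cite{CLM}, Theorem 3.5). If $\cG$ is an equivariant
coherent $\cO_Y$-module, its class in $K_T(V)$ is
\begin{equation}\label{char}
[\cG]=\operatorname{char}H^0(V,\cG)\cdot\prod_\beta(1-e^{-\beta}).
\end{equation}
Suppose that $\cG$ has generic rank $\rho>0$ on $Y$, and expand $[\cG]$ in the
variables $e^{\alpha_i}-1$. Then the part of lowest degree is the polynomial
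$\rho[Y]_T$ evaluated at these variables (\cite{MS}, Ch. 8).

\subsection{Equivariant Schubert calculus on $G/P$}
The classes $\cO^u=[\cO_{X^u}]$ and $\xi_w=[\cO_{X_w}(-\partial X_w)]$ form two
$R(T)$-bases of $K_T(X)$. They are dual for the equivariant Euler
characteristic: $\chi_T(X,\cO^u\cdot\xi_w)=\delta_{u,w}$ (see \cite{AGM}). It
follows that the class of the diagonal in $K_T(X\times X)$ is
\begin{equation}\label{diag}
\sum_v\cO^v\boxtimes\xi_v=\sum_v\xi_v\boxtimes\cO^v .
\end{equation}

\section{Stable maps to $G/P$}

Fix $n\ge2$ and an effective degree $d$. Let $\mb=\mb_{0,n+1}(X,d)$ be the
coarse moduli space of stable maps, with marked points $p_0,\dots,p_n$ and
evaluation maps $ev_0,\dots,ev_n$. It is an irreducible projective $G$-variety
of dimension $\dim X+\deg q^d+n-2$. The corresponding stack is smooth, and its
boundary has normal crossings, with one branch for each node of the curve
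(\cite{FP,KP}).

Call a node {\it separating} if $p_0$ lies on one side of it and both
$p_1,p_2$ lie on the other. Let $\db\subset\mb$ be the reduced divisor of maps
which have a separating node, and let $\mathcal{I}_{\db}$ be its ideal sheaf.

\begin{prop}\label{divisor}
There is an effective Cartier divisor $\overline A$ on $\mb$, with support
$\db$, such that $\cO(\overline A)\otimes ev_0^*H$ is globally generated and
defines a morphism which is injective on the locus of maps with irreducible
domain.
\end{prop}

\begin{proof}
For $n=2$ this is proved in \cite{BCMP}, \S 3.1 and Lemma 3.1, using Givental's
morphism to the space of quasimaps. Denote by $A_1$ the divisor obtained there
on $\mb_{0,3}(X,d)$.

On $\mb_{0,n+1}$, the cotangent line at $p_0$ defines Kapranov's morphism to
$\pp^{n-2}$ (\cite{Kap}). It collapses every component not containing $p_0$,
puts $p_0$ at infinity, and records $(p_1,\dots,p_n)\in\cx^n$ up to translation
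and scaling. It is injective on smooth curves. Let $A_2$ be the pull-back of
the hyperplane $p_1=p_2$. Its support consists of the curves with a separating
node.

Let $\varphi:\mb\to\mb_{0,3}(X,d)$ forget $p_3,\dots,p_n$, and let
$st:\mb\to\mb_{0,n+1}$ forget the map. Put
$\overline A=\varphi^*A_1+st^*A_2$. A stable map lies in $\varphi^*A_1$ exactly
when it has a separating node with positive degree on the side of $p_0$. It
lies in $st^*A_2$ exactly when it has a separating node with a second marked
point on that side. By stability every separating node is of at least one of
these kinds, so $\overline A$ has support $\db$.

The line bundle in the statement is the product of the globally generated
bundles $\varphi^*(\cO(A_1)\otimes ev_0^*H)$ and $st^*\cO(A_2)$. If the domain
is irreducible, parametrize it so that $(p_0,p_1,p_2)=(\infty,0,1)$. Then the
sections of the first bundle determine the map, and those of the second
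determine $p_3,\dots,p_n$.
\end{proof}

The proofs of (a) and (b) use only the following properties.

\begin{defn}\label{adm}
An {\it admissible variety} is a smooth irreducible projective $G$-variety $M$,
with equivariant maps $e_0,\dots,e_n:M\to X$ and a $G$-stable reduced snc
divisor $D$, which satisfies the following condition. For some effective
divisor $A$ with support $D$, the bundle $\cO(A)\otimes e_0^*H$ is globally
generated, and the morphism it defines has finite fibres on a dense $G$-stable
open set $M^o$.
\end{defn}

Let $\nu:M\to\mb$ be a projective $G$-equivariant log resolution of
$(\mb,\db)$. By Proposition \ref{divisor} it is admissible, with
$e_j=ev_j\circ\nu$, $D=\nu^{-1}(\db)_{red}$ and $A=\nu^*\overline A$. We check
in the Appendix that
\begin{equation}\label{res}
R\nu_*\cO_M(-D)=\mathcal{I}_{\db}.
\end{equation}

\section{Big equivariant quantum $K$-theory}

For $a_1,\dots,a_k\in K_T(X)$ define
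\[
\langle a_1,\dots,a_k\rangle_d
=\chi_T\Bigl(\mb_{0,k}(X,d),\prod_j ev_j^*a_j\Bigr),
\]
with the convention that this is zero if $d=0$ and $k<3$. Write
$t=\sum t_u\cO^u$, and put
\[
\lla a_1,\dots,a_k\rra=\sum_{d}\sum_{l\ge0}\frac{q^d}{l!}\,
\langle a_1,\dots,a_k,\underbrace{t,\dots,t}_{l}\rangle_d .
\]
The big quantum product on $K_T(X)_{\mathbb{Q}}[[q,t]]$ is determined by the
identities
\begin{equation}\label{product}
\chi_T\bigl(X,(a\star b)\cdot c\bigr)+\lla a\star b,c\rra=\lla a,b,c\rra
\end{equation}
(\cite{Gi,Le}). The next formula is \cite{BM}, Remark 5.3, and \cite{BCMP},
Proposition 2.2, when $n=2$. The inclusion--exclusion argument is Givental's.

\begin{prop}\label{euler}
With $(M,D)$ the resolution of $(\mb,\db)$ chosen in \S 4,
\[
N_{u_1,\dots,u_n}^{w,d}
=\chi_T\Bigl(M,\cO(-D)\cdot e_0^*\xi_w\cdot\prod_{j=1}^ne_j^*\cO^{u_j}\Bigr).
\]
\end{prop}

\begin{proof}
The operator $\Psi(a)=\sum_v\lla a,\xi_v\rra\,\cO^v$ has no constant term in
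$(q,t)$. Taking $c=\xi_v$ in (\ref{product}) gives
$(1+\Psi)(a\star b)=\sum_v\lla a,b,\xi_v\rra\,\cO^v$. So the coefficient of
$\cO^w$ in $\cO^{u_1}\star\cO^{u_2}$ is
\begin{equation}\label{chain}
\sum_{k\ge0}(-1)^k\sum_{v_1,\dots,v_k}
\lla\cO^{u_1},\cO^{u_2},\xi_{v_1}\rra\,\lla\cO^{v_1},\xi_{v_2}\rra\cdots
\lla\cO^{v_k},\xi_{v_{k+1}}\rra,\qquad v_{k+1}=w .
\end{equation}
To obtain $N_{u_1,\dots,u_n}^{w,d}$, we distribute the insertions
$\cO^{u_3},\dots,\cO^{u_n}$ and the degree $d$ among the $k+1$ factors in all
possible ways.

Let $\mathcal{D}_k$ be the stack of stable maps with a choice of $k$ separating
nodes. It is finite over the moduli stack $\mathcal{D}_0$. The separating nodes
of a curve lie on the path from $p_1$ to $p_0$, so they are linearly ordered.
This order provides the signs in a complex
\[
\cO_{\mathcal{D}_0}\to\cO_{\mathcal{D}_1}\to\cO_{\mathcal{D}_2}\to\cdots
\]
of sheaves on $\mathcal{D}_0$. Locally it is the tensor product of the maps
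$\cO\to\cO/(z)$, where $z$ runs over the smoothing parameters of the separating
nodes. It therefore resolves the ideal of the reduced divisor lying over $\db$.

Cutting at the chosen nodes identifies $\mathcal{D}_k$ with a disjoint union of
fibre products over $X$ of $k+1$ moduli stacks, one for each stable
distribution of $p_3,\dots,p_n$ and $d$. The evaluation maps are flat. So
(\ref{diag}) shows that the Euler characteristic of
$ev_0^*\xi_w\cdot\prod ev_j^*\cO^{u_j}$ on $\mathcal{D}_k$ is the contribution
of the $k$-th inner sum in (\ref{chain}). Taking the alternating sum and
pushing forward to the coarse space, we get
\[
N_{u_1,\dots,u_n}^{w,d}=\chi_T\Bigl(\mb,\mathcal{I}_{\db}\cdot
ev_0^*\xi_w\cdot\prod ev_j^*\cO^{u_j}\Bigr).
\]
We conclude by (\ref{res}) and the projection formula.
\end{proof}

If $m\le0$, the equivariant Riemann--Roch theorem shows that the Chern
character of $N_{u_1,\dots,u_n}^{w,d}$ equals the Gromov--Witten invariant
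$\int_{\mb}ev_0^*[X_w]_T\prod ev_j^*[X^{u_j}]_T$, of degree $-m$, plus terms of
higher degree. Since $y_i=-\alpha_i+\cdots$, this invariant is
$\sum_{|J|=-m}a_J\alpha^J$. For $n=2$ it is the coefficient studied in
\cite{Mi}, up to translation by the longest element of the Weyl group, which
exchanges positive and negative roots.

\section{The positivity Theorem}

\subsection{Preliminaries}
Fix an admissible variety $M$ and elements $u_1,\dots,u_n,w$ of $W^P$. Let $N$
be the Euler characteristic on the right side of Proposition \ref{euler}, and
put
\[
m=\dim M-\dim X+\ell(w)-\sum_j\ell(u_j),\qquad F=(-1)^mN=\sum_Ja_Jy^J .
\]
For the resolution of $\mb$ this agrees with the notation of the introduction.

Let $M_w=\tX_w\times_XM$ be the fibre product along $e_0$. By Lemma
\ref{trivial} it is a smooth irreducible projective $T$-variety, and the sum
$E$ of the pull-backs of $D$ and $\partial\tX_w$ is a reduced snc divisor. Let
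$V=U^n$, with $T$ acting by conjugation. The exponential map identifies $V$
with a $T$-module whose weights are positive roots. Define
\[
Z=\Bigl\{(b,f,x)\in V\times M_w\times\prod_{j=1}^n\tX^{u_j}\ :\
e_j(f)=b_j\tau(x_j)\text{ for }1\le j\le n\Bigr\}.
\]
The projection $\pi:Z\to V$ is projective and $T$-equivariant. We also write
$E$ for the pull-back of $E$ to $Z$.

\begin{lemma}\label{Z}
The scheme $Z$ is empty, or smooth and irreducible of dimension $\dim V+m$, and
$E$ is a reduced snc divisor on it. The class of $R\pi_*\cO_Z(-E)$ in
$K_T(V)=R(T)$ is $N$.
\end{lemma}

\begin{proof}
The variety $U\times\tX^u$ is open in $G\times^{B^-}\tX^u$, which by Lemma
\ref{trivial} is a locally trivial fibration over $X$ with smooth irreducible
fibre. Hence $Z$ is open in
\[
\widehat Z=M_w\times_{X^n}\prod_j\bigl(G\times^{B^-}\tX^{u_j}\bigr),
\]
a fibration of the same kind over $M_w$. This proves the first assertion.

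Put $R=M_w\times\prod\tX^{u_j}$. The subscheme $Z\subset V\times R$ is the
preimage of the diagonal of $X^n\times X^n$, and it has the expected
codimension. So $[\cO_Z]$ is the pull-back of the class of the diagonal.
Multiply by $\cO(-E)$, push forward to $V$, and restrict to the origin. By
(\ref{diag}) and the equality $\chi_T(\tX^u,\tau^*\xi_v)=\delta_{u,v}$, the
result is
\[
\chi_T\Bigl(M_w,\cO(-E)\cdot\prod_je_j^*\cO^{u_j}\Bigr).
\]
As $e_0$ is flat, (\ref{BS}) shows that $\cO_{M_w}(-E)$ pushes forward to the
class $\cO(-D)\cdot e_0^*\xi_w$ on $M$. So the last expression is $N$.
\end{proof}

If $Z$ is empty then $N=0$, and there is nothing to prove. From now on we
assume that $Z$ is not empty. Then $Y=\pi(Z)$ is an irreducible closed
$T$-stable subvariety of $V$.

\begin{lemma}\label{big}
There are a $T$-module $Q$, an equivariant map $\psi:Z\to\pp(Q)$, and an
effective divisor $A'$ with support $E$, such that
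$\cO(A')\simeq\psi^*\cO(1)$ equivariantly and $(\pi,\psi)$ has finite fibres on
a dense $T$-stable open set $Z^o\subset Z$.
\end{lemma}

\begin{proof}
On $M_w$, let $A'$ be the pull-back of $A$ plus the divisor of the section of
$H$ described in \S 2. It is $T$-invariant and has support $E$. The bundle
$\cO(A')$ is isomorphic to the pull-back of $\cO(A)\otimes e_0^*H$, so its
complete linear system defines an equivariant morphism $M_w\to\pp(Q)$. This
morphism has finite fibres on the open set $\Omega\subset M_w$ lying over both
$M^o$ and the open cell of $X_w$. The set $\Omega$ is not empty, since $M^o$ is
$G$-stable and so maps onto $X$.

Pull back $A'$ and this morphism to $Z$. Define $Z^o$ by the conditions that
$f\in\Omega$ and that each $x_j$ lies over the open cell of $X^{u_j}$. These
conditions define a nonempty open subset of the irreducible variety
$\widehat Z$, so $Z^o$ is dense in $Z$. On $Z^o$ the point $x$ is determined by
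$(b,f)$, and the lemma follows.
\end{proof}

\begin{prop}\label{sheaf}
The sheaf $\cG=\pi_*\bigl(\omega_{Z/V}(E)\bigr)$, where
$\omega_{Z/V}=\omega_Z\otimes\pi^*\omega_V^{-1}$, is a torsion-free
$\cO_Y$-module. Its class in $K_T(V)$ is $F^\vee$.
\end{prop}

\begin{proof}
It is torsion-free because $Z$ is integral and dominates $Y$. By Lemma
\ref{big}, $A'$ is nef and big relative to $Z\to Y$. So the higher direct
images of $\omega_{Z/V}(E)$ vanish by (\ref{KV}). Grothendieck duality now
gives an equivariant isomorphism
$\cG[m]\simeq R\mathcal{H}om(R\pi_*\cO_Z(-E),\cO_V)$, and we apply Lemma
\ref{Z}.
\end{proof}

For part (c) we need the following standard fact about logarithmic forms.

\begin{lemma}\label{lines}
Suppose that each point of a dense open subset of $Z$ lies on the image of a
nonconstant map $\gamma:\pp^1\to Z$ with $\gamma^{-1}(E)\subset\{\infty\}$.
Then $H^0(Z,\omega_Z(E))=0$, and hence $N=0$.
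\end{lemma}

\begin{proof}
Such maps form countably many families. So there are a smooth irreducible
variety $S$ and a dominant map $g:S\times\pp^1\to Z$, nonconstant along
$\pp^1$, with $g^{-1}(E)\subset S\times\{\infty\}$. Let $k=\dim Z$, and suppose
that $\eta$ is a nonzero section of $\omega_Z(E)=\Omega^k_Z(\log E)$. Then
$g^*\eta$ is a section of
\[
\Omega^k_{S\times\pp^1}\bigl(\log(S\times\{\infty\})\bigr)
=\bigl(\Omega^k_S\boxtimes\cO\bigr)\oplus
\bigl(\Omega_S^{k-1}\boxtimes\cO(-1)\bigr).
\]
The second summand has no nonzero sections. So the contraction of $g^*\eta$
with any vector $v$ tangent to $\pp^1$ is zero. But at a general point $dg$ is
surjective, $dg(v)\ne0$ for $v\neq0$, and $\eta$ is a nonzero form of top
degree. The contraction is therefore nonzero, a contradiction. Since $V$ is
affine we get $\cG=0$, and $N=0$ by Proposition \ref{sheaf}.
\end{proof}

\subsection{Proof of the Theorem}
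By Proposition \ref{euler}, the Theorem of the introduction follows from the
next statement.

\begin{thm}\label{main}
Assertions {\rm(a)} and {\rm(b)} hold for the character $N$ attached to any
admissible variety $M$, and $F_0$ is a positive integer multiple of
$[Y]_T(y_1,\dots,y_r)$ when $N\neq 0$. Assertion {\rm(c)} holds when $M$ is the
resolution of $\mb_{0,n+1}(X,d)$.
\end{thm}

\begin{proof}
Fix $J\in\nn^r$. The vector bundle $V_J$ on $\pp_J$ is a sum of line bundles
$\cO(\beta)$ with $\beta$ a positive root, so it is globally generated. For a
section $s$ of $V_J$, let $\Sigma\subset Z_J$ be the preimage of $s(\pp_J)$
under $Z_J\to V_J$. Parts (a) and (b) rest on the following Claim, which is
proved afterwards.\\

\noindent{\it Claim: Let $Z'\subset Z$ be a dense $T$-stable open set. For
general $s$:
\begin{enumerate}
\item[(i)] $\Sigma$ is empty, or smooth and projective of pure dimension
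$m+|J|$. The set $\Sigma\cap Z'_J$ is dense in $\Sigma$, and $\omega_{Z/V}$
restricts to $\omega_\Sigma\otimes\cO(J+\one)$.
\item[(ii)] $\Sigma\ne\emptyset$ if and only if $J\ge K$ for some exponent $K$
of $[Y]_T$.
\item[(iii)] $a_J=\dim H^0\bigl(\Sigma,\omega_\Sigma(E)\otimes\cO(\one)\bigr)$.
\end{enumerate}}

\smallskip
{\it Part} (a). By (iii), all the $a_J$ are nonnegative integers. It remains to
see that only finitely many are nonzero (cf. \cite{BCMP}, Lemma 10.1). Set
every $y_i$ equal to one variable $y$. Then $F$ becomes a Laurent polynomial in
$1+y$ with nonnegative Taylor coefficients. If it had a pole at $y=-1$, these
coefficients would eventually alternate in sign. So it is a polynomial, and
$\sum_{|J|=k}a_J=0$ for large $k$.

\smallskip
{\it Part} (b). If $N\ne0$ then $\cG\ne0$ by Proposition \ref{sheaf}. Being
torsion-free, $\cG$ has rank $\rho>0$ on $Y$. Its class is
$F^\vee=\sum a_J\prod(e^{\alpha_i}-1)^{J_i}$. By \S 3.1 we get
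$F_0=\rho[Y]_T(y)$, which is a covolume polynomial.

Suppose that $a_J>0$. Then $\Sigma\neq\emptyset$ by (iii), so $J\ge K$ for some
exponent $K$ of $F_0$ by (ii). By (a), each character occurring in $N$ has the
form $e^{-\mu}=\prod(1+y_i)^{\mu_i}$ with $\mu\ge0$. One of them must contain
the monomial $y^J$, and for that one $J\le\mu$.

Conversely, suppose that $K\le J\le\mu$ as in the statement. Then
$\Sigma\neq\emptyset$ by (ii). The character $e^\mu$ occurs in $[\cG]$. So by
(\ref{char}) there is a nonzero section $\eta$ of $\omega_{Z/V}(E)$ of some
weight $\lambda\ge\mu$. It induces a section of
$\omega_{Z/V}(E)\otimes\cO(-\lambda)$ on $Z_J$. Apply (i) with
$Z'=\{\eta\neq0\}$. We obtain a nonzero section of
\[
\omega_\Sigma(E)\otimes\cO(J+\one-\lambda).
\]
Since $\lambda\ge J$, the bundle $\cO(\lambda-J)$ is globally generated.
Multiplying by a general section of it gives a nonzero section of
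$\omega_\Sigma(E)\otimes\cO(\one)$. Thus $a_J>0$ by (iii).

\smallskip
{\it Part} (c). Suppose that $d_i>\sum_kc_{ik}n_k$ for some $i$. We verify the
hypothesis of Lemma \ref{lines}. The variety $Z$ maps properly and birationally
onto
\[
\overline Z=\{(b,f)\in V\times\mb:\ f(p_0)\in X_w,\
f(p_j)\in b_jX^{u_j}\text{ for }1\le j\le n\},
\]
and $E$ is the preimage of $\db\cup ev_0^{-1}(\partial X_w)$. A rational curve
through a general point of $\overline Z$ lifts to $Z$, so we may work in
$\overline Z$. At a general point $(b,f)$, the domain of $f$ is $\pp^1$ and
$f(p_0)\notin\partial X_w$.

The projection $G/B\to X$ is proper and Zariski locally trivial, so $f$ lifts
to a map $\tilde f:\pp^1\to G/B$. Choose a lift whose degree
$\tilde d=\sum\tilde d_k\alpha_k^\vee$ has $\sum\tilde d_k$ minimal. Let $P_k$
be the minimal parabolic subgroup attached to $\alpha_k$. Pull back the
$\pp^1$-bundle $G/B\to G/P_k$ along the map $\pp^1\to G/P_k$ induced by
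$\tilde f$. This gives a ruled surface $S_k\to\pp^1$. Each section of $S_k$
defines a map to $G/B$ of some degree $d'\in\tilde d+\z\alpha_k^\vee$, and has
self-intersection $\langle\alpha_k,d'\rangle$.

If $\alpha_k\in\Delta_P$, all these maps lift $f$. Since $S_k$ has a section of
nonpositive self-intersection, minimality gives
$\langle\alpha_k,\tilde d\rangle\le0$. On the other hand
\[
\sum_kc_{ik}\langle\alpha_k,\tilde d\rangle=\langle\omega_i,\tilde d\rangle
=d_i>\sum_kc_{ik}n_k .
\]
So there is a root $\alpha_k\notin\Delta_P$ for which
$\delta=\langle\alpha_k,\tilde d\rangle$ is at least $n_k+1$.

Write $S_k$ as the bundle of lines in a rank two bundle $\mathcal{E}$, twisted
so that $\tilde f$ is given by a nowhere vanishing section $\sigma$. We then
have an exact sequence
\[
0\to\cO\xrightarrow{\ \sigma\ }\mathcal{E}\to\cO(\delta)\to0 .
\]
Choose a nonzero section of $\cO(\delta)$ which vanishes at $p_0$ and at the
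$n_k$ points $p_j$ with $u_js_k<u_j$. As $H^1(\pp^1,\cO)=0$, it lifts to a
section $\sigma'$ of $\mathcal{E}$. After subtracting a multiple of $\sigma$,
we may assume that $\sigma'(p_0)=0$. For all but finitely many $c\in\cx$, the
section $\sigma+c\sigma'$ has no zeros and defines a map $f_c:\pp^1\to X$ of
degree $d$, with $f_0=f$. These maps are distinct, because the fibres of
$G/B\to G/P_k$ embed in $X$.

We have $f_c(p_j)=f(p_j)$ if $j=0$ or $u_js_k<u_j$. For the other $j$, the
preimage of $b_jX^{u_j}$ in $G/B$ is a union of fibres of $G/B\to G/P_k$, so
again $f_c(p_j)\in b_jX^{u_j}$. Hence $c\mapsto(b,f_c)$ extends to a
nonconstant map $\pp^1\to\overline Z$, along which $ev_0$ is constant.

Finally, $\sigma+c\sigma'$ is nonzero at $p_0$ for {\it every} $c\in\cx$. So at
an exceptional finite value of $c$, the stable limit consists of the original
line, still carrying $p_0$, with trees attached at other points. Each $p_j$
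lies at its original position or on the tree attached there. The original
positions of $p_1$ and $p_2$ are distinct, so there is no separating node. Our
curve therefore meets $\db\cup ev_0^{-1}(\partial X_w)$ at most at $c=\infty$,
and $N=0$ by Lemma \ref{lines}.
\end{proof}

\begin{proof}[Proof of the Claim]
Let $\Gamma=H^0(\pp_J,V_J)$. The evaluation map $\Gamma\times\pp_J\to V_J$ is a
surjection of vector bundles, so it is smooth with irreducible fibres. By Lemma
\ref{Z},
\[
\mathcal{Z}=(\Gamma\times\pp_J)\times_{V_J}Z_J
\]
is smooth and irreducible, of dimension $\dim\Gamma+|J|+m$, and $E$ pulls back
to an snc divisor on it. The map $\mathcal{Z}\to\Gamma$ is projective, and
$\Sigma$ is its fibre over $s$.

(i) Apply generic smoothness to $\mathcal{Z}$ and to all intersections of
components of $E$. For general $s$, it follows that $\Sigma$ is empty or smooth
of pure dimension $m+|J|$, and that $E$ restricts to a reduced snc divisor on
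it. The preimage of $Z_J\smallsetminus Z'_J$ has smaller dimension than
$\mathcal{Z}$, so it contains no component of a general fibre. As $\Sigma$ has
the expected codimension in $Z_J$, its normal bundle is the pull-back of $V_J$.
By adjunction, $\omega_{Z/V}$ restricts to
$\omega_{\Sigma/\pp_J}=\omega_\Sigma\otimes\cO(J+\one)$.

(ii) The image of $\Sigma$ in $\pp_J$ is $s^{-1}(Y_J)$. By the same dimension
count, this set is empty or of pure codimension $\operatorname{codim}_VY$. Its
components, with positive multiplicities, represent the class
\[
[Y]_T(h_1,\dots,h_r)\in H^*(\pp_J)
=\z[h_1,\dots,h_r]/(h_1^{J_1+1},\dots,h_r^{J_r+1}).
\]
So $\Sigma$ is nonempty exactly when this class is nonzero, which is the stated
condition.

(iii) Since $\Sigma$ has the expected codimension, the maps $s$ and
$Z_J\to V_J$ are Tor independent. By base change and Lemma \ref{Z}, the
push-forward of $\cO_\Sigma(-E)$ to $K(\pp_J)$ is the image of $N$. Formula
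(\ref{coef}) and Serre duality give
\[
a_J=(-1)^{m+|J|}\chi\bigl(\Sigma,\cO(-E)\otimes\cO(-\one)\bigr)
=\chi\bigl(\Sigma,\omega_\Sigma(E)\otimes\cO(\one)\bigr).
\]
It remains to show that the higher cohomology vanishes. Put $h=\sum h_i$.
Choose $c>0$ such that the product of the relative $\cO(1)$ with $\cO(c\one)$
is ample on the projective bundle $\pp(Q)_J$. By Lemma \ref{big}, its pull-back
under $\Sigma\to\pp(Q)_J$ has class $A'+ch$. Over a given point of $\pp_J$ the
$V$-coordinate is fixed by $s$, so this map has finite fibres on
$\Sigma\cap Z^o_J$. That set is dense in $\Sigma$ by (i). Hence $A'+ch$ is nef
and big on every component of $\Sigma$. For $0<\varepsilon<1/c$, the same is
true of
\[
h+\varepsilon A'=\varepsilon(A'+ch)+(1-\varepsilon c)h .
\]
Now apply (\ref{KV}) to the map from each component of $\Sigma$ to a point.
\end{proof}

\noindent{\it Remark:} If $N\ne0$, the degree of $F_0$ is the codimension of
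$Y$ in $V$. Recall also that $UB^-$ is dense in $G$. So the non-equivariant
structure constant is nonzero if and only if the equivariant one is nonzero and
some stable map of degree $d$ sends its marked points into general translates
of $X_w,X^{u_1},\dots,X^{u_n}$.

\section{Variants of the Theorem}

Positivity survives the insertion of ancestor classes, that is, of the classes
$1-L^{-1}$ for cotangent lines $L$ pulled back from a moduli space of stable
curves. These bundles are globally generated, so the following statement
applies.

\begin{cor}
Let $L_1,\dots,L_k$ be globally generated line bundles on $\mb_{0,n+1}$, with
trivial $T$-action. Then
\[
(-1)^{m-k}\chi_T\Bigl(\mb,\ \mathcal{I}_{\db}\cdot ev_0^*\xi_w\cdot
\prod_{j=1}^nev_j^*\cO^{u_j}\cdot\prod_{l=1}^k(1-st^*L_l^{-1})\Bigr)
\in\nn[y_1,\dots,y_r].
\]
\end{cor}

\begin{proof}
Pull back general sections of the $L_l$ to the resolution $M$. They are
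$G$-invariant. By Bertini's theorem, their common zero scheme is empty or
smooth of codimension $k$, the divisor $D$ restricts to an snc divisor on it,
and each of its components meets $M^o$. Its class is the pull-back of
$\prod(1-st^*L_l^{-1})$. Since $G$ is connected, each component is $G$-stable,
hence admissible. Apply Theorem \ref{main} to each component and add the
results.
\end{proof}

The next two examples show that two natural strengthenings of the Theorem are
false.

\begin{example}
The corollary fails for descendants. Take $X=\pp^1$, $d=1$, $n=2$ and
$u_1=u_2=w=id$, so that $m=2$. The cotangent line at $p_1$ on
$\mb_{0,3}(\pp^1,1)$ is $L=\cO(D_1)$, where $D_1$ is the divisor separating
$p_1$ from $p_0,p_2$. In degree one $D_1$ is disjoint from $\db$, and
$(ev_0,ev_1)$ identifies it with $\pp^1\times\pp^1$. Therefore
\[
\chi_T\bigl(\mb,\mathcal{I}_{\db}\cdot ev_0^*\xi_{id}\cdot(1-L^{-1})\bigr)
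=\chi_T(\pp^1,\cO)=1,
\]
whereas the predicted sign is $(-1)^{m-1}=-1$.
\end{example}

\begin{example}
The homogenization of $F$ need not have M-convex support, so it need not be a
covolume polynomial. Take $X=G/B$ of type $D_5$, with Dynkin edges
$12,23,34,35$, and
\[
w=s_1s_2s_4s_3s_5s_2s_4s_3s_2s_4,\qquad u=s_2s_4s_3s_2s_4 .
\]
The constant $N_{u,w}^{w,0}$ is the restriction of $\cO^u$ to the fixed point
$wB$. By the formula of Graham and Willems (\cite{Gr2,Wi}),
\[
F=\sum_I\prod_{l\in I}(e^{-\beta_l}-1),
\]
where $I$ runs over the subwords of the word for $w$ whose Demazure product is
$u$. The roots $\beta_l=s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l}$, for
$l=1,\dots,10$, have simple root coordinates
\[
10000,\ 11000,\ 00010,\ 11110,\ 11111,\ 00110,\ 11100,\ 11211,\ 11101,\ 00111 .
\]
The term indexed by $I$ has nonnegative coefficients in $y$, and
$\sum_{l\in I}\beta_l$ is its unique maximal exponent.

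Every $I$ omits positions $1$ and $5$. Let $O$ be the set of the other omitted
positions, and let $\theta=\sum_{l\ne1,5}\beta_l$. The sets $O=\{6\}$ and
$O=\{7\}$ give Demazure product $u$. The sets $O=\emptyset$ and $O=\{2\}$ do
not, since they give the longest element of $\langle s_2,s_3,s_4\rangle$. The
inequality $\sum_{l\in O}\beta_l\le\beta_7$ holds only for
$O=\emptyset,\{2\},\{7\}$. So $\theta-\beta_7$ is a maximal exponent of $F$,
although the exponent $\theta-\beta_6$ has larger total degree. If the
homogenization had M-convex support, the exchange axiom applied to the
homogenizing variable would force all maximal exponents to have the same total
degree.
\end{example}

\section{Appendix - Resolving the boundary}

Here we prove formula (\ref{res}).

\begin{lemma}
Let $\nu:M\to\mb$ be a projective log resolution of $(\mb,\db)$, and let
$D=\nu^{-1}(\db)_{red}$. Then $\nu_*\cO_M(-D)=\mathcal{I}_{\db}$, and
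$R^i\nu_*\cO_M(-D)=0$ for $i>0$.
\end{lemma}

\begin{proof}
The first equality holds because $\mb$ is normal. In the \'etale topology,
$\mb$ is locally the quotient by a finite group of a smooth variety on which the
reduced preimage of $\db$ has normal crossings. In particular $\mb$ is
$\mathbb{Q}$-factorial. Let $\varepsilon>0$ be small and rational. On such a
chart, $K_{\mb}+(1-\varepsilon)\db$ pulls back to the canonical divisor plus a
$\mathbb{Q}$-divisor. In the latter, a prime divisor with ramification index
$e$ has coefficient $1-e\varepsilon<1$ if it lies over $\db$, and $1-e\le0$
otherwise. So the pair $(\mb,(1-\varepsilon)\db)$ is Kawamata log terminal
(\cite{KM}, Proposition 5.20). This means that
\[
K_M+\varepsilon\nu^*\db=\nu^*(K_{\mb}+\db)+\Theta,
\]
where all coefficients of $\Theta$ are greater than $-1$. Rounding up gives
$K_M+D\ge\lfloor\nu^*(K_{\mb}+\db)\rfloor$. Since $K_M+D$ pushes forward to the
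divisor $K_{\mb}+\db$, it follows that
\[
\nu_*\omega_M(D)=\cO(K_{\mb}+\db).
\]
The higher direct images of $\omega_M(D)$ vanish by (\ref{KV}), applied to
$A=\nu^*\overline A$. By Grothendieck duality,
\[
R\nu_*\cO_M(-D)\simeq R\mathcal{H}om\bigl(\cO(K_{\mb}+\db),\omega_{\mb}\bigr).
\]
On a Kawamata log terminal variety, the sheaf of a $\mathbb{Q}$-Cartier Weil
divisor is Cohen--Macaulay (\cite{KM}, Corollary 5.25). Hence the right side is
concentrated in degree zero.
\end{proof}

\end{document}
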